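\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\osc}{\operatorname{osc}}

\title{Exact localization of stuck walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study walks on $\bbZ$ that are repelled by their local time on the two adjacent edges and attracted by their local time further away. We show that an interaction energy decreases along the trajectories, up to a controlled error, and we use its minimizer to locate the walk. We obtain almost sure localization on a deterministic number of sites. This proves a conjecture of Erschler, T\'oth and Werner, and extends it to the critical parameters and to attractions of arbitrary range.
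\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of the problem}

This paper is about a nearest-neighbour walk $(X_n)$ on $\bbZ$, started at $0$, which is pushed by its own local times. We give the label $j$ to the edge $\{j-1,j\}$, so that the site $x$ lies between the edges $x$ and $x+1$. Let $\ell_n(j)$ be the number of crossings of the edge $j$, in either direction, during the first $n$ steps. Given $\alpha\ge0$ and $\beta>0$, the \emph{stream} at the site $x$ is
\begin{equation}\label{eq:ETW}
\Delta_n(x)=2\beta\big(-\alpha\ell_n(x-1)+\ell_n(x)-\ell_n(x+1)+\alpha\ell_n(x+2)\big),
\end{equation}
and the walk moves according to
\begin{equation}\label{eq:walk}
\bbP(X_{n+1}=X_n\pm1\mid X_0,\dots,X_n)=\frac1{1+e^{\mp\Delta_n(X_n)}}.
\end{equation}
In terms of the occupation measure $\mu_n=\ell_n/n$, the stream is a discrete gradient:
\begin{equation}\label{eq:gradient}
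\Delta_n(x)=U_n(x)-U_n(x+1),\qquad U_n=W*\ell_n=n\,W*\mu_n,
\end{equation}
where $W(0)=2\beta(1-\alpha)$, $W(\pm1)=-2\beta\alpha$, and $W$ vanishes elsewhere.

For $\alpha=0$ this is the ``true'' self-avoiding walk with bond repulsion, studied by T\'oth \cite{To}. The general model is due to Erschler, T\'oth \& Werner \cite{ETW1,ETW2}. They discovered that for $\alpha>1/3$ the walk can be confined to a finite interval, whose length diverges as $\alpha\downarrow1/3$. Put
$$
\alpha_1=+\infty,\qquad \alpha_L=\frac1{1+2\cos\frac{2\pi}{L+2}}\quad(L\ge2),
$$
a sequence that decreases to $1/3$. It is proved in \cite{ETW1} that, for $\alpha_{L+1}<\alpha<\alpha_L$, the walk gets stuck on $L+2$ sites with positive probability, and almost surely does not get stuck on fewer. This led to the following

\begin{conjecture}[Erschler, T\'oth \& Werner \cite{ETW1}]
If $\alpha_{L+1}<\alpha<\alpha_L$, then almost surely the walk eventually gets stuck on exactly $L+2$ sites.
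\end{conjecture}

The closest earlier result is that of Kious \cite{Ki}. He proved that, for these values of $\alpha$, the walk almost surely localizes on $L+2$ or $L+3$ sites, and he established the conjecture for $L=1$. To our knowledge, every case $L\ge2$ has remained open, as has the behaviour at the critical values $\alpha=\alpha_L$. The difficulty is that $L+3$ sites also carry an equilibrium profile, whose boundary streams point inwards, so that a law of large numbers cannot exclude it. A comparable gap once existed for the vertex-reinforced random walk on $\bbZ$, between the work of Pemantle \& Volkov \cite{PV} and the five-point theorem of Tarr\`es \cite{Ta}.\medskip

Our approach comes from the self-interacting diffusions of Bena\"im, Ledoux \& Raimond \cite{BLR}, and more precisely from the work of Kleptsyn \& Kurtzmann \cite{KK} on a diffusion in $\bbR^d$ with drift $-\nabla W*\mu_t$, where $W$ is uniformly convex. They treat separately the \emph{shape} of $\mu_t$ and its \emph{position}. The shape converges because a free energy decreases, at a known rate, when $\mu_t$ moves towards the Gibbs measure of its own potential. The position, which a translation-invariant energy cannot see, is then controlled through the minimum of that potential.

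We follow the same plan, although here $W$ is not convex and, because of the factor $n$ in~\eqref{eq:gradient}, the temperature tends to zero. The proofs are self-contained.

\subsection{Main results}

We prove the conjecture, and we show that a critical value behaves like the interval below it.

\begin{theorem}[Main result]\label{t:main}
Let $L\ge1$, $\beta>0$, and let $\alpha$ be a real number with $\alpha_{L+1}<\alpha\le\alpha_L$. Almost surely, the walk \eqref{eq:ETW}--\eqref{eq:walk} is bounded and visits exactly $L+2$ sites $c_\infty,\dots,c_\infty+L+1$ infinitely often.

Moreover, if $\alpha\ne\alpha_L$, then almost surely
$$
\mu_n(c_\infty+j)=\frac1Z\,\sin\frac{\omega j}2\,\sin\frac{\omega(L+2-j)}2+O\Big(\frac{\log n}n\Big),\qquad1\le j\le L+1,
$$
where $\omega=\arccos\frac{1-\alpha}{2\alpha}$ and $Z$ is the normalization constant.
\end{theorem}

The argument uses very little of the particular form of $W$. For a finitely supported function $\mu$ on the edges, define the \emph{energy}
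$$
\mF(\mu)=\sum_{i,j}\mu(i)W(i-j)\mu(j).
$$

\begin{theorem}\label{t:general}
Consider the walk \eqref{eq:walk}--\eqref{eq:gradient}, where $W:\bbZ\to\bbR$ is
\begin{itemize}
\item[1)] even;
\item[2)] repulsive at contact: $\kappa:=W(0)-W(1)>0$;
\item[3)] attractive elsewhere: $a_i:=W(i+1)-W(i)\ge0$ for all $i\ge1$.
\end{itemize}
Assume that
\begin{equation}\label{eq:threshold}
\sum_{i\ge1}(2i+1)a_i>\kappa,
\end{equation}
the sum being possibly infinite. Then $\sup_n|X_n|$ has an exponential tail, and there is a deterministic integer $N$ such that almost surely exactly $N$ edges are crossed infinitely often. Almost surely, $\mu_n$ is within $O(\log n/n)$ of the set of probability measures on these edges that minimize $\mF$.

If \eqref{eq:threshold} fails, the walk is almost surely unbounded.
\end{theorem}

\begin{remark}
No decay or growth condition is imposed on $(a_i)$. For a summable $W$, condition \eqref{eq:threshold} reads $\sum_jW(j)<0$. The analogous condition governs the existence of stationary states for aggregation equations with quadratic diffusion \cite{BDF}.
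\end{remark}

The number $N$ is given by a variational problem.

\begin{definition}\label{def:N}
Let $\lambda_k$ be the minimum of $\mF$ over the probability measures on $\{1,\dots,k\}$, and let $m=\inf\{k\ge1:\lambda_{k+1}=\lambda_k\}$. We shall see in \S\ref{ss:energy} that, under \eqref{eq:threshold}, $m$ is finite, the minimizer $\rho_m$ on $\{1,\dots,m\}$ is unique, and $W*\rho_m(0)\ge\lambda_m$. If this inequality is strict, we call $W$ \emph{regular} and put $N=m$. Otherwise we call $W$ \emph{critical} and put $N=m+1$.
\end{definition}

As in \cite{KK}, the proof has two parts. One concerns the position of the walk:

\begin{theorem}\label{t:position}
Assume 1)--3) and \eqref{eq:threshold}. Then $\sup_n|X_n|$ has an exponential tail, and almost surely the sites visited infinitely often are $c_\infty,\dots,c_\infty+N$ for some random integer $c_\infty$.
\end{theorem}

The other concerns the shape of the occupation measure. We write $\rho'=\rho(\cdot-1)$ for the shift of a measure $\rho$.

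\begin{theorem}\label{t:shape}
Under the same assumptions, almost surely
$$
\mu_n(c_\infty+\cdot)=t_n\rho_m+(1-t_n)\rho_m'+O\Big(\frac{\log n}n\Big)
$$
for some $t_n\in[0,1]$. In the regular case one can take $t_n=1$.
\end{theorem}

\begin{remark}
In the critical case the minimizers on $N$ edges form the segment $[\rho_m,\rho_m']$. We do not claim that $t_n$ converges.
\end{remark}

\subsection{Outline of the proof and physical interpretation}

This subsection is informal, and the proofs do not rely on it.

\subsubsection{Freezing the potential}
If $U_n$ were frozen, the walk in a finite interval would spend on the edge $j$ a fraction of its time proportional to $e^{-nW*\mu_n(j)}$. This is the Gibbs measure of \cite{KK} at temperature $1/n$. The entropy therefore drops out of the free energy, only $\mF$ remains, and the walk should add mass where $U_n$ is smallest.

At such a temperature we cannot count on mixing. Assumption~3) replaces it: once the walk has left a site, the stream there can only turn towards the walk. So the walk is always near the bottom of the visited landscape, except for the effect of its last jumps against the stream. The use of these ``upstream jumps'', and the monotonicity behind it, go back to Kious \cite{Ki}.

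\subsubsection{Physical interpretation: a droplet}
Think of $\mu_n$ as a liquid that resists compression and is held together by attraction. On a short interval, the decrease of $\mF$ brings the liquid to its equilibrium profile. If the interval has fewer than $m$ edges, this profile erodes the two banks at linear speed, and the liquid spreads. At width $N$ it forms a droplet $\psi$ whose banks rise.

\subsubsection{The force on the droplet}
To locate the walk, place a test copy of $\psi$ in the potential $U_n$, and let $S_n$ be the energy that it loses by moving one step to the right. This force is an average of the streams over $N$ consecutive sites, which we call a \emph{gate}. Linear relations between streams and local times already appear in \cite{ETW1,Ki}.

Because $\psi$ minimizes the energy, $S_n$ does not change while the walk is in the gate, does not decrease while the walk is on its right, and does not increase while the walk is on its left. On the other hand, crossing the gate from right to left requires upstream jumps of a size comparable to $S_n$. So each side of the gate reinforces itself.

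\subsubsection{Conclusion}
In the regular case, the decrease of energy shows that every stay in the gate is short. The walk then has too few occasions to make large upstream jumps, and one side wins. Hence every gate is crossed finitely many times, which leaves room for at most $N$ edges.

In the critical case a stay may be exponentially long, because the banks are not eroded. We then compare the rates of escape over the two banks, up to a constant factor.

\subsection{Outline of the paper}
Section~\ref{s:prelim} contains the pathwise estimates: the control of upstream jumps, the minimizers of $\mF$, the decrease of energy and the properties of gates. The theorems are proved in Section~\ref{s:proofs}. The appendix proves a relaxation estimate that is needed only in the critical case.

\section{Preliminaries}\label{s:prelim}

From now on $W$ satisfies 1)--3). The letters $C,c$ denote positive constants that may change from line to line and, unless otherwise stated, depend only on $W$. We write $t^\pm=\max(\pm t,0)$, and $|\cdot|$ is the supremum norm. A \emph{minimizer on $k$ edges} is a probability measure on $\{1,\dots,k\}$ of energy $\lambda_k$.

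\subsection{Markovian form; costs and defects}

The pair $(X_n,U_n)$ is a Markov chain. We allow it to start from any site $X_0$ and any function $U_0$, so that $U_n=U_0+W*\ell_n$. The lemmas and propositions below hold for all such initial states. They can therefore be applied after a stopping time, and after a translation or a reflection of $\bbZ$. Step $n$ is the step from $X_n$ to $X_{n+1}$.

A crossing of the edge $e$ adds to $\Delta(x)$ the quantity
\begin{equation}\label{eq:increment}
W(x-e)-W(x+1-e)=
\begin{cases}
-a_{x-e},&e<x,\\
\kappa,&e=x,\\
-\kappa,&e=x+1,\\
a_{e-x-1},&e>x+1.
\end{cases}
\end{equation}
More generally, if $\phi$ has finite support, it adds to $\sum_x\phi(x)\Delta(x)$ the quantity
\begin{equation}\label{eq:parts}
W*\phi(e)-W*\phi(e-1).
\end{equation}
If $\phi\ge0$ is supported in $\{1,\dots,k\}$, then by \eqref{eq:increment} this quantity is non-negative for $e\ge k+2$ and non-positive for $e\le0$.

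\begin{definition}
The \emph{cost} of step $n$ and the \emph{defect} of the site $x$ at time $n$ are
$$
\eta_n=\big((X_{n+1}-X_n)\Delta_n(X_n)\big)^-,\qquad
D_n(x)=\begin{cases}\Delta_n(x)^-,&x<X_n,\\0,&x=X_n,\\ \Delta_n(x)^+,&x>X_n.\end{cases}
$$
\end{definition}

By \eqref{eq:walk},
\begin{equation}\label{eq:cost}
\bbP(\eta_n>y\mid X_0,\dots,X_n)\le e^{-y},\qquad y\ge0.
\end{equation}
The Borel--Cantelli lemma then gives
\begin{equation}\label{eq:log}
\max_{t\le n}\eta_t=O(\log n)\quad\text{almost surely.}
\end{equation}

\begin{lemma}\label{l:defect}
\begin{enumerate}
\item[i)] We have $D_{n+1}(x)\le D_n(x)$ for $x\ne X_n$, and $D_{n+1}(X_n)\le\eta_n+\kappa$.
\item[ii)] If step $n$ crosses an edge $e\in\{1,\dots,k\}$, then
$$
U_n(e)\le\min_{1\le j\le k}U_n(j)+\eta_n+\sum_{x=1}^{k-1}D_n(x).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
i) Let $x<X_n$. Either $X_{n+1}=x$, and then $D_{n+1}(x)=0$, or the crossed edge is at least $x+2$, and then $\Delta(x)$ does not decrease. If $x=X_n$ and the walk jumps to the right, then $\Delta_{n+1}(x)=\Delta_n(x)-\kappa\ge-\eta_n-\kappa$. The other cases are symmetric.

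ii) For $j>e$ we have $U_n(e)-U_n(j)=\sum_{x=e}^{j-1}\Delta_n(x)$, and $e\ge X_n$. A term with $x>X_n$ is at most $D_n(x)$. The term $x=X_n$ occurs only if the walk jumps to the left, and then it is at most $\eta_n$. The case $j<e$ is symmetric.
\end{proof}

\subsection{Energy functional}\label{ss:energy}

Let $H_k$ be the space of functions on $\{1,\dots,k\}$ with sum zero. If a minimizer $\rho$ on $k$ edges is positive on all of them, the first and second order conditions give
\begin{equation}\label{eq:EL}
W*\rho=\lambda_k\ \text{ on }\{1,\dots,k\},\qquad \mF(\rho+d)-\lambda_k=\mF(d)\ge0\ \text{ for }d\in H_k.
\end{equation}

\begin{proposition}\label{p:ground}
For every integer $k\le m$ there is a unique minimizer $\rho_k$ on $k$ edges. It is positive and symmetric, and $\mF$ is positive definite on $H_k$. The number
$$
\gamma_k:=W*\rho_k(0)-\lambda_k=W*\rho_k(k+1)-\lambda_k
$$
is negative if $k<m$, and non-negative if $k=m$. Finally, $m\ge2$, and $m$ is finite if and only if \eqref{eq:threshold} holds.
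\end{proposition}
\begin{proof}
The first assertions are trivial for $k=1$. Let $2\le k\le m$, so that $\lambda_k<\lambda_{k-1}$, and suppose that a minimizer vanishes at $j$. Move the mass lying to the right of $j$ by one unit to the left. By 3) the energy does not increase, so $\lambda_{k-1}\le\lambda_k$, a contradiction. Thus every minimizer $\rho$ is positive and satisfies \eqref{eq:EL}. If $\mF(d)=0$ for some non-zero $d\in H_k$, the line $\rho+\bbR d$ would contain a minimizer that is not positive. So $\mF$ is positive definite on $H_k$, and uniqueness and symmetry follow.

The function $\rho_k-\rho_k'$ is a non-zero element of $H_{k+1}$, and
\begin{equation}\label{eq:shift}
\mF(\rho_k-\rho_k')=2\lambda_k-2\sum_j\rho_k'(j)\,W*\rho_k(j)=-2\rho_k(k)\gamma_k.
\end{equation}
Hence $\gamma_k<0$ for $k<m$. If $m$ is finite, $\rho_m$ is also a minimizer on $m+1$ edges, and differentiating $\mF$ in the direction $\delta_{m+1}-\rho_m$ gives $\gamma_m\ge0$. Since $\gamma_1=-\kappa$, we have $m\ge2$.

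Assume \eqref{eq:threshold}, and choose $r$ such that
$$
\sum_{|j|<r}\big(W(j)-W(r)\big)=\kappa-\sum_{i=1}^{r-1}(2i+1)a_i<0.
$$
Let $n\ge r$, and let $d\in H_{3n}$ equal $1$ on $\{1,\dots,n\}$, $-1$ on $\{2n+1,\dots,3n\}$ and $0$ in between. By 3),
$$
\frac{\mF(d)}{2n}\le\sum_{|j|<n}\Big(1-\frac{|j|}n\Big)\big(W(j)-W(n)\big)\le\sum_{|j|<r}\Big(1-\frac{|j|}n\Big)\big(W(j)-W(r)\big).
$$
This is negative for large $n$, and then $m<3n$.

Conversely, assume that \eqref{eq:threshold} fails and that $m$ is finite. After adding a constant to $W$, we may suppose that $W$ is summable, that $W\le0$ off the origin, and that $\sum_jW(j)\ge0$. Then $W*\rho_m\le0$ outside $\{1,\dots,m\}$, and also inside, because $\lambda_m\le W*\rho_m(0)$. As its sum is non-negative, $W*\rho_m$ vanishes identically. Evaluating at $0$ gives $W(1)=0$, so $W=\kappa\delta_0$, which contradicts $W*\rho_m=0$.
\end{proof}

When $m$ is finite, we define the \emph{droplet} by $\psi=\rho_m$ in the regular case, and by $\psi=\frac12(\rho_m+\rho_m')$ in the critical case.

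\begin{lemma}\label{l:psi}
The droplet is a positive symmetric minimizer on $N$ edges, $W*\psi=\lambda_m$ on these edges, and
$$
\gamma:=W*\psi(0)-\lambda_m=W*\psi(N+1)-\lambda_m>0.
$$
In the critical case, the zeros of $\mF$ in $H_N$ are the multiples of $\rho_m-\rho_m'$.
\end{lemma}
\begin{proof}
Only the critical case needs a proof. Then $W*\rho_m=\lambda_m$ on $\{0,\dots,m+1\}$. So $W*\psi=\lambda_m$ on $\{1,\dots,N\}$, and $\mF(\psi)=\lambda_m=\lambda_N$. Moreover,
$$
2\gamma=W*\rho_m(-1)-W*\rho_m(0)=\sum_{j=1}^m\rho_m(j)a_j.
$$
If this sum vanished, $W$ would be constant on $\{1,\dots,m+1\}$, and we would have $\gamma_m=-\kappa\rho_m(1)<0$. Hence $\gamma>0$.

The zeros of the non-negative form $\mF$ on $H_N$ form a subspace. By Proposition~\ref{p:ground} it meets the hyperplane $H_m$ only at $0$, and by \eqref{eq:shift} it contains $\rho_m-\rho_m'$.
\end{proof}

\subsection{Decrease of energy}

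The next statement is our zero-temperature counterpart of the free energy estimate of \cite{KK}. The recursion in its proof is also familiar from herding algorithms \cite{CWS}.

\begin{proposition}\label{p:decrease}
Let $\rho$ be a positive minimizer on $k$ edges, and let $A\ge1$. Suppose that $|\Delta_0(x)|\le A$ for $1\le x\le k-1$, and that the first $n$ steps cross edges of $\{1,\dots,k\}$ and have cost at most $A$. Then
$$
n^2\big(\mF(\mu_n)-\lambda_k\big)=\mF(\ell_n-n\rho)\le CA^2,
$$
where $C$ depends only on $W$ and $\rho$.
\end{proposition}
\begin{proof}
The equality is \eqref{eq:EL}. Put $d_t=\ell_t-t\rho\in H_k$ and $V_t=W*d_t$. Minima and oscillations below are taken over $\{1,\dots,k\}$, where $U_t=U_0+t\lambda_k+V_t$.

By Lemma~\ref{l:defect}~i), the defects of the sites $1,\dots,k-1$ stay below $A+\kappa$. Since $\osc U_0\le kA$, part~ii) of that lemma shows that the edge $e$ crossed at a step $t<n$ satisfies $V_t(e)\le\min V_t+CA$. As $d_{t+1}=d_t+\delta_e-\rho$, we get
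\begin{align*}
\mF(d_{t+1})-\mF(d_t)&=2\Big(V_t(e)-\sum_j\rho(j)V_t(j)\Big)+\mF(\delta_e-\rho)\\
&\le-2(\min\rho)\osc V_t+CA.
\end{align*}
Both $\sqrt{\mF(d)}$ and $\osc(W*d)$ are seminorms on $H_k$, and the first vanishes whenever the second does. So the first is bounded by a multiple of the second, and
$$
\mF(d_{t+1})\le\mF(d_t)-c\sqrt{\mF(d_t)}+CA.
$$
Thus $\mF(d_t)$ starts at $0$, increases by at most $CA$ at each step, and does not increase when it exceeds $(CA/c)^2$.
\end{proof}

\begin{corollary}\label{c:exit}
Let $1\le k<m$ and $A\ge1$. Suppose that $|\Delta_0(x)|\le A$ for $0\le x\le k$, and that the first $n$ steps cross edges of $\{1,\dots,k\}$ and have cost at most $A$. Then $n\le CA$, where $C$ depends only on $W$ and $k$. In particular, the walk almost surely leaves every interval with fewer than $m$ edges.
\end{corollary}
\begin{proof}
For $t\le n$, Propositions~\ref{p:ground} and~\ref{p:decrease} give $|\ell_t-t\rho_k|\le CA$. Hence $\Delta_t(0)\le t\gamma_k+CA$. For $t=n$ or $t=n-1$ we have $X_t>0$, and then $\Delta_t(0)\ge-A-\kappa$ by Lemma~\ref{l:defect}. Since $\gamma_k<0$, this gives $n\le CA$. If the walk stayed in the interval forever, \eqref{eq:log} would give $n=O(\log n)$.
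\end{proof}

\subsection{Gates}\label{ss:gate}

Assume that $m$ is finite. The \emph{gate} is the set of sites $G=\{1,\dots,N\}$, and its \emph{inner sites} are $2,\dots,N-1$. The force on the droplet is
$$
S_n=\sum_{x\in G}\psi(x)\Delta_n(x)=\sum_j\big(\psi(j)-\psi'(j)\big)U_n(j).
$$
Put $\theta=0$ in the regular case and $\theta=1$ in the critical case, and define
\begin{align*}
R_n&=\max\Big\{\Delta_n(1)^-,\dots,\Delta_n(N-1)^-,\ \big(\Delta_n(N)+\theta\Delta_n(1)^+\big)^-\Big\},\\
\bar R_n&=\max\Big\{\Delta_n(2)^+,\dots,\Delta_n(N)^+,\ \big(\Delta_n(1)-\theta\Delta_n(N)^-\big)^+\Big\}.
\end{align*}
In the regular case, $R_n$ is the largest defect in the gate when the walk is on its right. In the critical case it discounts a barrier that is common to the two ends. The reflection $x\mapsto N+1-x$ exchanges $R$ with $\bar R$ and changes the sign of $S$.

\begin{lemma}\label{l:gate}
\begin{enumerate}
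\item[i)] A crossing of one of the edges $2,\dots,N$ does not change $S$. A crossing of the edge $N+1$ adds $\gamma$ to $S$, and a crossing of the edge $1$ subtracts $\gamma$.
\item[ii)] A crossing of an edge $e>N+1$ does not decrease $S$ and does not increase $R$. A crossing of the edge $N+1$ increases $R$ by at most $\kappa$.
\item[iii)] We have $-R_n\le S_n\le\bar R_n$. Moreover, $|\Delta_n(x)|\le C(R_n+S_n^+)$ at the inner sites, and in the regular case at all sites of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~i) follows from \eqref{eq:parts} and Lemma~\ref{l:psi}. Part~ii) follows from \eqref{eq:increment}, since $R$ is a non-increasing function of each stream.

For iii), write $S_n+R_n=\sum_{x\in G}\psi(x)(\Delta_n(x)+R_n)$. In the regular case every term is non-negative. In the critical case this remains true once the terms $x=1$ and $x=N$ are grouped, because $\psi(1)=\psi(N)$ and
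$$
\Delta_n(1)+\Delta_n(N)=\big(\Delta_n(N)+\Delta_n(1)^+\big)-\Delta_n(1)^-\ge-2R_n.
$$
This gives $S_n\ge-R_n$ and the bounds on the streams. By reflection, $S_n\le\bar R_n$.
\end{proof}

\section{Proofs}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:position}}

We state two propositions, derive the theorem from them, and then prove them. The first describes a single stay in the gate. Let $\tau=\inf\{n:X_n\notin G\}$.

\begin{proposition}\label{p:stay}
From every initial state, $\tau$ is almost surely finite. Moreover, let $A\ge1$, and assume that $X_0=N$, $R_0\le A$ and $S_0\le A$.
\begin{enumerate}
\item[i)] For every $y\ge1$, with probability at least $1-CAe^{-cy}$, either
$$
X_\tau=N+1\ \text{ and }\ R_\tau\le\max(R_0,y),\qquad\text{or}\qquad X_\tau=0\ \text{ and }\ \bar R_\tau\le y.
$$
\item[ii)] With a probability bounded below by a positive number that depends only on $A$ and $W$, we have $X_\tau=N+1$ and $R_\tau\le\max(R_0,CS_0^-)+C$.
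\end{enumerate}
\end{proposition}

The second describes a crossing of the gate from right to left. Let $T=\inf\{n:X_n=0\}$.

\begin{proposition}\label{p:crossing}
Let $A\ge1$, and assume that $X_0\ge N+1$ and $R_0\le A$.
\begin{enumerate}
\item[i)] For every $y\ge1$, $\ \bbP(T<\infty,\ \bar R_T>y)\le CA^2e^{-cy}$.
\item[ii)] $\bbP(T=\infty)\ge p(A)$, where $p(A)>0$ depends only on $A$ and $W$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:position}]
We first bound the range. At the first visit to a site $x\ge0$, only edges $e\le x$ have been crossed. By \eqref{eq:increment}, all streams to the right of $x$ are non-positive, so $\bar R=0$ for the gate $x+G$. By the reflected form of Proposition~\ref{p:crossing}~ii), the conditional probability of ever reaching $x+N+1$ is at most $1-p(1)$. By symmetry, for every integer $j\ge0$,
$$
\bbP\Big(\sup_n|X_n|\ge j(N+1)\Big)\le2\,(1-p(1))^j.
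$$

Next, let $E$ be the event that the gate $G$ is crossed infinitely often. With the constants of Proposition~\ref{p:crossing}~i), choose $A_1\ge1$ such that
$$
\sum_{i\ge1}C(2^iA_1)^2e^{-c2^{i-1}A_1}\le\frac12.
$$
Start from any state with $X_0\ge N+1$, and choose $j$ with $R_0\le2^jA_1$. Apply Proposition~\ref{p:crossing}~i) and its reflection alternately, with $y=A/2$. With probability at least $1/2$, either fewer than $j$ crossings are ever completed, or the $j$-th crossing ends with $R\le A_1$ (if it ends on the right) or $\bar R\le A_1$ (if it ends on the left). In the latter case, with conditional probability at least $p(A_1)$, no further crossing is completed.

Therefore $\bbP(E)\le1-p(A_1)/2$ from every state with $X_0\ge N+1$. On $E$ the walk is infinitely often in such a state, while by L\'evy's zero--one law $\bbP(E\mid X_0,\dots,X_n)\to1$ almost surely on $E$. Hence $\bbP(E)=0$. The same holds for all translates of $G$.

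Since the walk is bounded, the sites visited infinitely often form a finite interval, in which the walk eventually stays. This interval has at most $N+1$ sites, for otherwise some gate would be crossed infinitely often. It has more than $N$ sites, because by Proposition~\ref{p:stay} every stay in a gate ends.
\end{proof}

\subsubsection{Crossing a gate}

\begin{proof}[Proof of Proposition~\ref{p:crossing}]
Let $s_1<s_2<\cdots$ be the times before $T$ at which the walk enters $G$; there may be finitely many. Each entry is a step from $N+1$ to $N$. Put $\Sigma_i=S_{s_i}$. By Lemma~\ref{l:gate}, $S_n$ is non-decreasing for $n<T$, and
\begin{equation}\label{eq:Sigma}
\Sigma_i\ge i\gamma-A.
\end{equation}

i) Put $y_i=\max(y,(\Sigma_i-\gamma)/2)$, which is non-decreasing in $i$. Call the $i$-th stay \emph{good} if it satisfies the conclusion of Proposition~\ref{p:stay}~i) with $y_i$ in place of $y$. If the first $i-1$ stays are good, Lemma~\ref{l:gate}~ii) and \eqref{eq:Sigma} give
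$$
R_{s_i}\le\max(A,y_i)+i\kappa\le C(A+y+\Sigma_i^+).
$$
On this event, the conditional probability that the $i$-th stay is not good is at most
$$
C(A+y+\Sigma_i^+)\,e^{-cy_i}\le C'A\,e^{-c'y}\,e^{-c'(i\gamma-A)^+}.
$$
Summing over $i$, we see that all stays are good with probability at least $1-CA^2e^{-cy}$.

Suppose that they are all good and that $T$ is finite. Then $T$ is the end of some stay $i$, and
$$
\Sigma_i-\gamma=S_T\le\bar R_T\le y_i.
$$
This forces $y_i=y$, so $\bar R_T\le y$.

ii) Let $K>2\gamma+2$, and let $t$ be the first time at which $X_t\ge N+1$ and $S_t\ge K$. The stays that begin before $\min(t,T)$ have $-A\le\Sigma_i\le K+\gamma$. By \eqref{eq:Sigma}, there are at most $C(A+K)$ of them.

Require each of these stays to satisfy the conclusion of Proposition~\ref{p:stay}~ii). As long as they do, $R\le CA+Ci\le C(A+K)$ at both ends of the $i$-th one. So the requirement is met with a probability bounded below in terms of $A$ and $K$. When it is met, either $t=T=\infty$, or $t<T$ and $R_t\le C(A+K)$.

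In the second case, $T<\infty$ would imply $\bar R_T\ge S_T\ge K-\gamma>K/2$. By part~i), this has conditional probability at most $C(A+K)^2e^{-cK}$, which is less than $1/2$ for a suitable $K=K(A)$.
\end{proof}

\subsubsection{One stay in a gate: the regular case}

We begin with an observation valid in both cases. If $X_0=N$, and if $\tau$ is finite and the first $\tau$ steps have cost at most $z$, then
\begin{equation}\label{eq:cheap}
R_\tau\le\max(R_0,z+\kappa)\ \text{ if }X_\tau=N+1,\qquad \bar R_\tau\le z+\kappa\ \text{ if }X_\tau=0.
\end{equation}
Indeed, in each case the left-hand side is at most $\max_{x\in G}D_\tau(x)$. By Lemma~\ref{l:defect}, a site visited before $\tau$ has defect at most $z+\kappa$. Any other site of $G$ has defect at most $D_0(x)\le R_0$, and there is no such site when $X_\tau=0$.

\begin{proof}[Proof of Proposition~\ref{p:stay} in the regular case]
The gate contains $m-1$ edges, so $\tau$ is finite by Corollary~\ref{c:exit}.

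For i), we may assume $y>\kappa$, by enlarging $C$. By Lemma~\ref{l:gate}~iii), the initial streams in $G$ are at most $CA$ in absolute value. By Corollary~\ref{c:exit}, there is therefore an integer $n\le C(A+y)$ such that $\tau\le n$ whenever the first $n$ steps have cost at most $y-\kappa$. By \eqref{eq:cost}, this condition fails with probability at most $ne^{\kappa-y}$. When it holds, \eqref{eq:cheap} gives the conclusion.

For ii), the first step goes to the right with probability at least $1/(1+e^A)$, and then $R_\tau\le R_0+\kappa$.
\end{proof}

The regular case is all that the conjecture requires.

\subsubsection{One stay in a gate: the critical case}

Now $N=m+1\ge3$. Let $v_n$ be the vector of the streams at the inner sites, and put
$$
B^l=\frac1{\rho_m(1)}\sum_x\rho_m(x)\Delta_n(x),\qquad B^r=-\frac1{\rho_m(1)}\sum_x\rho_m'(x)\Delta_n(x).
$$
By \eqref{eq:parts} and the equality $\gamma_m=0$, these two \emph{barriers} do not change when an edge of $\{2,\dots,N\}$ is crossed. So they are constant for $n<\tau$, and for such $n$
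\begin{equation}\label{eq:barriers}
\begin{gathered}
|\Delta_n(1)-B^l|\le C_0|v_n|,\qquad|\Delta_n(N)+B^r|\le C_0|v_n|,\\
S_n=\tfrac12\rho_m(1)(B^l-B^r),
\end{gathered}
\end{equation}
where $C_0=1/\rho_m(1)$.

The \emph{reflected walk} follows \eqref{eq:walk} at the inner sites and always steps inwards from $1$ and $N$. Before $\tau$, the true walk is the reflected walk, killed with probability $1/(1+e^{\Delta_n(1)})$ at each visit to $1$ and with probability $1/(1+e^{-\Delta_n(N)})$ at each visit to $N$. The following lemma is proved in the appendix.

\begin{lemma}\label{l:reflected}
For every $q>0$ there is a constant $C$, depending only on $q$ and $W$, with the following property. The reflected walk, started from any state, has stopping times $\sigma_0<\sigma_1<\cdots$ such that $\bbE\sigma_0\le C(1+|v_0|)$ and, for every $i$:
\begin{enumerate}
\item[i)] at time $\sigma_i$ the walk is at an inner site and $|v_{\sigma_i}|\le C$;
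\item[ii)] $\sigma_{i+1}-\sigma_i\ge N$;
\item[iii)] given the past up to $\sigma_i$, the expectation of $\sum_{\sigma_i\le n<\sigma_{i+1}}e^{q|v_n|}$ is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:stay} in the critical case]
Apply the lemma with $q=C_0+1$, and call the steps $\sigma_i,\dots,\sigma_{i+1}-1$ the $i$-th \emph{cycle}. Put $h^l=e^{-(B^l)^+}$, $h^r=e^{-(B^r)^+}$ and $h=h^l+h^r$.

Condition on the past up to $\sigma_i$, on the event $\{\sigma_i<\tau\}$. By \eqref{eq:barriers}, the killing probability at $N$ is at most $h^re^{C_0|v_n|}$. So, for $z\ge0$, the probability of leaving to the right during this cycle with $|v_{\tau-1}|\ge z$ is at most $Ch^re^{-z}$. On the other hand, with probability at least $ch^r$ the walk goes straight to the right and leaves during this cycle, with $|v_{\tau-1}|\le C$. The same bounds hold on the left.

Thus the probability of leaving during a cycle lies between $ch$ and $Ch$. It follows that $\tau$ is finite and that, given $\tau>\sigma_0$, the expected number of cycles begun before $\tau$ lies between $c/h$ and $C/h$. Summing over the cycles, we obtain, conditionally on $\tau>\sigma_0$,
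\begin{gather}
\bbP(|v_{\tau-1}|\ge z)\le Ce^{-z},\quad\bbP(X_\tau=0)\le\frac{Ch^l}h,\quad\bbP(X_\tau=N+1)\le\frac{Ch^r}h,\label{eq:upper}\\
\bbP(X_\tau=N+1,\ |v_{\tau-1}|\le C)\ge\frac{ch^r}h.\label{eq:lower}
\end{gather}

i) By Lemma~\ref{l:gate}~iii), $|v_0|\le CA$, so $\bbE\sigma_0\le CA$. Let $z\ge1$, and discard the following events.
\begin{enumerate}
\item[a)] One of the first $\min(\sigma_0,\tau)$ steps has cost greater than $z$. By \eqref{eq:cost}, this has probability at most $CAe^{-z}$.
\item[b)] Before $\tau$, an inward step from $1$ or $N$ has cost greater than $z$. This has probability at most $e^{-z}$, because at the first occasion for such a step the walk must either make it or leave.
\item[c)] $\tau>\sigma_0$ and $|v_{\tau-1}|\ge z$.
\item[d)] $\tau>\sigma_0$, and the walk leaves to the right although $B^r-(B^l)^+>z$, or to the left although $B^l-(B^r)^+>z$.
\end{enumerate}
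By \eqref{eq:upper}, the last two events have probability at most $Ce^{-z}$.

If $\tau\le\sigma_0$, then \eqref{eq:cheap} applies. Suppose that $\tau>\sigma_0$ and $X_\tau=N+1$. Since c) was discarded, $|v_\tau|\le Cz$. Since d) was discarded, \eqref{eq:barriers} gives
$$
\Delta_\tau(N)+\Delta_\tau(1)^+\ge(B^l)^+-B^r-Cz\ge-Cz.
$$
Since b) was discarded, Lemma~\ref{l:defect} gives $\Delta_\tau(1)^-\le z+\kappa$ if the site $1$ has been visited, and $\Delta_\tau(1)^-\le R_0$ otherwise. Hence $R_\tau\le\max(R_0,Cz)$. If instead $X_\tau=0$, the symmetric argument gives $\bar R_\tau\le Cz$, because the site $N$ has been visited. Taking $z=y/C$ proves~i) for large $y$, and the remaining values of $y$ are covered by enlarging the constant.

ii) From $R_0\le A$, $|v_0|\le CA$ and \eqref{eq:barriers}, we get $B^r-(B^l)^+\le CA$. Let $M$ be a large number depending on $A$. If $B^r\le M$, then $\Delta_0(N)\ge-M-CA$, and we conclude with a single step to the right, as in the regular case.

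Otherwise both barriers exceed $M-CA>0$, and $h^r/h\ge ce^{-CA}$. By Markov's inequality, $\sigma_0\le CA$ with probability at least $3/4$. During the first $CA$ steps we have $|v_n|\le C'A$, so for large $M$ the walk is killed during these steps with probability at most $1/4$. Thus $\bbP(\tau>\sigma_0)\ge1/2$. By \eqref{eq:lower}, with probability at least $ce^{-CA}$ the walk leaves to the right with $|v_{\tau-1}|\le C$. On this event \eqref{eq:barriers} gives $\Delta_\tau(1)>0$, if $M$ is large enough, and
$$
R_\tau\le(B^r-B^l)^++C\le CS_0^-+C.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{t:shape}}

Fix a trajectory satisfying \eqref{eq:log} and the conclusion of Theorem~\ref{t:position}, and translate it so that $c_\infty=0$. After some time $s$, only the edges $1,\dots,N$ are crossed. Proposition~\ref{p:decrease} is a pathwise statement, so we may apply it from time $s$, with $\rho=\psi$ and $A=O(\log n)$. It gives
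$$
\mF\big(\ell_n-\ell_s-(n-s)\psi\big)=O(\log^2n).
$$

In the regular case, $\mF$ is positive definite on $H_N$, so $\ell_n=n\rho_m+O(\log n)$. In the critical case, Lemma~\ref{l:psi} shows that $\ell_n-n\psi$ is within $O(\log n)$ of a multiple of $\rho_m-\rho_m'$. This gives the stated formula with a real number $t_n$. Since $\mu_n(1)$ and $\mu_n(N)$ are non-negative, $t_n$ is within $O(\log n/n)$ of $[0,1]$, and it can be taken in this interval.\qed

\subsection{Proof of Theorems~\ref{t:general} and~\ref{t:main}}

Under \eqref{eq:threshold}, Theorem~\ref{t:general} follows from Theorems~\ref{t:position} and~\ref{t:shape}, together with \eqref{eq:EL} and Lemma~\ref{l:psi}. If \eqref{eq:threshold} fails, then $m=\infty$, and by Corollary~\ref{c:exit} the walk leaves every finite interval.

For the walk \eqref{eq:ETW} we have $\kappa=2\beta$, $a_1=2\beta\alpha$ and $a_i=0$ for $i\ge2$, so \eqref{eq:threshold} means $\alpha>1/3$. It remains to identify $N$ and $\rho_m$. For this we use the trigonometric profiles of \cite{ETW1}.

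We have $\alpha=1/(1+2\cos\omega)$, so the assumption of Theorem~\ref{t:main} reads
$$
L+2\le2\pi/\omega<L+3,
$$
with equality exactly when $\alpha=\alpha_L$. Let $k_0=\lceil2\pi/\omega\rceil-2$. For $1\le k\le\min(m,k_0)$, consider the function on $\bbZ$
$$
p_k(j)=\sin\frac{\omega j}2\,\sin\frac{\omega(k+1-j)}2=\frac12\cos\Big(\omega j-\frac{\omega(k+1)}2\Big)-\frac12\cos\frac{\omega(k+1)}2.
$$
It is positive on $\{1,\dots,k\}$ and vanishes at $0$ and $k+1$. Since $1-\alpha-2\alpha\cos\omega=0$, the function $W*p_k$ is constant.

The restriction of $p_k$ to $\{1,\dots,k\}$ therefore has a constant potential on these edges. As $\mF$ is positive definite on $H_k$, this restriction equals $Z_k\rho_k$ for some $Z_k>0$. Restricting changes the potential at $0$ by $2\beta\alpha\,p_k(-1)$, so
$$
Z_k\gamma_k=2\beta\alpha\,p_k(-1)=-2\beta\alpha\,\sin\frac\omega2\,\sin\frac{\omega(k+2)}2.
$$
This is negative for $k<k_0$. For $k=k_0$ it is non-negative, and it vanishes exactly when $2\pi/\omega$ is an integer. By Proposition~\ref{p:ground}, $m=k_0$.

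If $\alpha\ne\alpha_L$, then $m=L+1$ and $W$ is regular. If $\alpha=\alpha_L$, then $m=L$ and $W$ is critical. In both cases $N=L+1$, and Theorem~\ref{t:main} follows from Theorems~\ref{t:position} and~\ref{t:shape}.\qed

\section*{Appendix: Relaxation of the reflected walk}

We prove Lemma~\ref{l:reflected} by comparing the walk with a deterministic flow. The passage from the stability of a fluid limit to that of a Markov chain is a standard method in queueing theory; see Dai \cite{Dai}.

After a translation, the edges of the gate are $1,\dots,m$ and its inner sites are $1,\dots,m-1$. A \emph{fluid path} is a Lipschitz function $t\mapsto v_t\in\bbR^{m-1}$ on a compact time interval starting at $0$, together with a measurable family of probability measures $\pi_t$ on the edges, such that for almost every $t$ and every inner site $x$
\begin{equation}\label{eq:fluid}
\begin{gathered}
\dot v_t(x)=W*\pi_t(x)-W*\pi_t(x+1),\\
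v_t(x)>0\ \Rightarrow\ \pi_t(x)=0,\qquad v_t(x)<0\ \Rightarrow\ \pi_t(x+1)=0.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:fluid}
There is $T_0>0$ such that every fluid path satisfies $v_t=0$ for $t>T_0|v_0|$.
\end{lemma}
\begin{proof}
For almost every $t$, \eqref{eq:fluid} holds and $\dot v_t(x)=0$ whenever $v_t(x)=0$. Fix such a time and drop it from the notation. Put $r(x)=\dot v(x)^+$ if $v(x)<0$, and $r(x)=0$ otherwise. We claim that
\begin{equation}\label{eq:claim}
\pi(x+1)=0\quad\Longrightarrow\quad\sum_{j\le x}\pi(j)\le C\sum_{y\le x}r(y),\qquad1\le x\le m-1.
\end{equation}

Take $j\le x$ with $\pi(j)>0$, and let $b\in\{j,\dots,x\}$ be the smallest index with $\pi(b+1)=0$. By \eqref{eq:fluid}, $v(y)=0$ for $j\le y<b$, and $v(b)\le0$. Let $k=b-j+1$, which is less than $m$, and let $\phi$ be the translate of $\rho_k$ supported on $\{j,\dots,b\}$. Then, as in \eqref{eq:parts},
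$$
r(b)\ge\phi(b)\dot v(b)=\sum_y\phi(y)\dot v(y)=\sum_e\pi(e)\big(W*\phi(e)-W*\phi(e-1)\big).
$$
In the last sum, the term $e=j$ equals $|\gamma_k|\pi(j)$, the terms with $j<e\le b+1$ vanish, and those with $e>b+1$ are non-negative. Hence
$$
|\gamma_k|\,\pi(j)\le r(b)+C\sum_{e<j}\pi(e),
$$
and \eqref{eq:claim} follows by induction on $j$.

If $v(x)<0$ and $\dot v(x)<0$, then $\pi(x+1)=0$ and $r(x)=0$. So \eqref{eq:increment} and \eqref{eq:claim} give $|\dot v(x)|\le C\sum_{y<x}r(y)$. Integrating the derivative of $v_t(x)^-$, we obtain
$$
\int r_t(x)\,\mathrm{d}t\le v_0(x)^-+C\sum_{y<x}\int r_t(y)\,\mathrm{d}t.
$$
By induction on $x$, all these integrals are at most $C|v_0|$.

By \eqref{eq:claim}, the mass of $\pi_t$ lying to the left of some edge of zero mass has time integral at most $C|v_0|$. By symmetry, so has the mass lying to the right of such an edge. When $v_t\ne0$, some edge has zero mass, and these two masses add up to at least $1$. Therefore the set $\{t:v_t\ne0\}$ has measure at most $T_0|v_0|$. Applying this bound from a time at which $v$ vanishes shows that $v$ then stays at $0$.
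\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:reflected}]
Put $T_1=T_0+1$. We first show that there is $\varepsilon>0$ such that, for all $A\ge1/\varepsilon$, the following holds for every path in the gate and every integer $n\in[T_1A,T_1A+2]$:
\begin{quote}
if $|v_0|\le A$, and at most $\varepsilon A$ of the first $n$ steps are steps from inner sites with cost greater than $\varepsilon A$, then $|v_n|\le A/2$.
\end{quote}
Otherwise, take counterexamples with $\varepsilon\to0$. Divide time, local times and streams by $A$, and interpolate linearly. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly on $[0,T_1]$ to Lipschitz functions $(\ell_t,v_t)$ with $|v_0|\le1$ and $|v_{T_1}|\ge1/2$. The derivative $\pi_t=\dot\ell_t$ is a probability measure and satisfies the first line of \eqref{eq:fluid}.

Suppose that $v_t(x)>0$ on a compact time interval. During the corresponding steps, every jump from $x$ to the left eventually has cost greater than $\varepsilon A$. Since the crossings of the edge $x$ alternate in direction, there are at most $2\varepsilon A+1$ of them. So $\pi_t(x)=0$ almost everywhere on this interval. The case $v_t(x)<0$ is symmetric. The limit is thus a fluid path, which contradicts Lemma~\ref{l:fluid}.

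Now let $A_0\ge\max(1/\varepsilon,N)$, to be chosen below. Put $n_0=0$ and $Y_i=\max(|v_{n_i}|,A_0)$, and let $n_{i+1}$ be the first time $n\ge n_i+T_1Y_i$ at which the reflected walk is at an inner site. Then $N\le n_{i+1}-n_i\le T_1Y_i+2$. Since the streams have bounded increments, there are constants $C_1$ and $q'$, independent of $A_0$, such that
\begin{equation}\label{eq:block}
|v_{n_{i+1}}|\le C_1Y_i,\qquad\sum_{n_i\le n<n_{i+1}}e^{q|v_n|}\le e^{q'Y_i}.
\end{equation}

By \eqref{eq:cost} and a union bound over the sets of costly steps, the conditional probability that $|v_{n_{i+1}}|>Y_i/2$ is at most $2^{T_1Y_i+2}e^{-\varepsilon^2Y_i^2}$. Let $f(z)=z$ or $f(z)=e^{q'z}$. If $A_0$ is large enough, the expectation of $f(|v_{n_{i+1}}|)$, given the past up to $n_i$, is at most
$$
f(Y_i/2)+f(C_1Y_i)\,2^{T_1Y_i+2}e^{-\varepsilon^2Y_i^2}\le\tfrac34f(Y_i).
$$

Let $\sigma_0<\sigma_1<\cdots$ be the times $n_i$, $i\ge1$, at which $|v_{n_i}|\le A_0$. At every other time $n_i$ with $i\ge1$, we have $Y_i=|v_{n_i}|$. Hence, given the past up to $n_i$, the sum of the $f(Y_j)$ over the blocks from $n_i$ to the next of the times $\sigma$ has expectation at most $4f(Y_i)$. With $f(z)=z$, this shows that all the times $\sigma$ are finite and that $\bbE\sigma_0\le C(1+|v_0|)$. With $f(z)=e^{q'z}$ and \eqref{eq:block}, it gives~iii). Properties i) and~ii) hold by construction.
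\end{proof}

\end{document}
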